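\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Gal}{{\mathcal G}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fr}{\operatorname{Fr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Representations of anisotropic groups in characteristic $p$]{On abstract representations of anisotropic algebraic groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a reductive group over a field of characteristic $p$ has an endomorphism taking every rational semisimple element to a rational conjugate of its $q$-th power, where $q$ is a power of $p$. A few primes must be excluded if the field is imperfect. We deduce the unequal characteristic case of the Borel--Tits theorem for anisotropic groups of all types. In equal characteristic, we reduce the classification of irreducible abstract representations to perfect ground fields.
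\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

This paper has two goals. The first is to construct, for a reductive group $G$ over a field $k$ of positive characteristic, an endomorphism of $G(k)$ that behaves like an Adams operation. The second is to use it to prove rigidity theorems for abstract representations of $G(k)$ with no assumption on the $k$-rank of $G$.

Let $G$ be an absolutely almost simple group over an infinite field $k$. If $G$ is $k$-isotropic, let $G(k)^+$ be the subgroup generated by the $k$-points of the unipotent radicals of its parabolic $k$-subgroups. Borel and Tits \cite{BT} proved that a homomorphism from $G(k)^+$ to an absolutely simple adjoint group over a field $K$, with Zariski-dense image, comes from a field embedding $k \to K$ and an isogeny. In particular, no such homomorphism exists if $k$ and $K$ have different characteristics. Non-reductive targets were later treated by Seitz \cite{Sei}, by I.~Rapinchuk \cite{IR}, and by Boyarchenko and Rapinchuk \cite{BR}. All of these arguments start from root subgroups.

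An anisotropic group has no root subgroups over $k$, and far less is known in that case (see the survey \cite{W3}). There are results for various classical groups \cite{HO}, Weisfeiler's theorems for real closed fields \cite{W1} and for groups split by a quadratic extension \cite{W2}, and superrigidity over global fields \cite{M, V}. Each of these uses either a special field or a good supply of $k$-subgroups. In general there is no such supply: some groups of type $E_8$ have no proper nontrivial connected $k$-subgroups other than maximal tori \cite{GG}. As far as we are aware, for a general anisotropic group in characteristic $p$ it was not even known whether $G(k)$ could embed in $GL_n(\C)$.

Our starting point is a step in \cite[Lemma 3.2]{BR}, which exploits the fact that $x \mapsto x^q$ is an endomorphism of a commutative ring of characteristic $p$ when $q$ is a power of $p$. Up to conjugacy, this fact survives in noncommutative situations. For example, let $D$ be a central division $k$-algebra of degree $d$ prime to $p$, and take $q \equiv 1 \pmod d$. The base change of $D$ along $a \mapsto a^q$ has Brauer class $q[D] = [D]$, so $D$ has an endomorphism $F$ that is semilinear with respect to this map. If $g \in D$ is separable over $k$, then $F(g)$ and $g^q$ have the same minimal polynomial, so they are conjugate by the Skolem--Noether theorem.

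Our first result extends this to reductive groups. Given a connected reductive group $G$ over a field $k$ of characteristic $p>0$, we call $(G,k)$ a {\it tame pair} if either $k$ is perfect, or every irreducible component of the absolute root system of $G$ satisfies the corresponding condition below:
$$
\begin{array}{c|c|c|c}
A_n & B_n,\ C_n,\ D_n\ (\text{except } D_4) & D_4,\ G_2,\ F_4,\ E_6,\ E_7 & E_8 \\ \hline
p \nmid 2(n+1) & p > 2 & p > 3 & p > 5
\end{array}
$$
For $p>5$, the only pairs left out have $k$ imperfect and a component $A_n$ with $p \mid n+1$.

\begin{thm}\label{T-1}
Let $(G,k)$ be a tame pair. Then there exist a power $q>2$ of $p$ and a purely inseparable $k$-isogeny $F \colon G \to G$ with the following property. For every maximal $k$-torus $T \subset G$, there is an element $c \in G(k)$ such that
$$
c \, F(t) \, c^{-1} = t^q \ \ \ \text{for all} \ t \in T.
$$
In particular, $F(g)$ is conjugate to $g^q$ in $G(k)$ for every semisimple $g \in G(k)$.
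\end{thm}

\noindent The essential points are that a single $F$ serves all the tori and that the conjugating elements are $k$-rational. They make the last assertion a statement about the abstract group $G(k)$, which is therefore passed on by abstract homomorphisms. Two of the ideas involved have well-known antecedents. Frobenius was used to realize Adams operations by Quillen \cite{Q}. The periodicity of twisted forms under Frobenius (Lemma \ref{L-Periodic}) is close to the reduction of torsors to finite subgroups in \cite{CGR}.

We now state the main result. Let $k^{perf}$ denote the perfect closure of $k$. If $K$ has characteristic $p$, let $\Fr_q$ be the map that raises the entries of a matrix over $K$ to the $q$-th power. All representations are finite-dimensional.

\begin{thm}\label{T-2}
Let $(G,k)$ be a tame pair with $k$ infinite, and let $F$ and $q$ be as in Theorem \ref{T-1}. Let $K$ be an algebraically closed field and $\rho \colon G(k) \to GL_n(K)$ an abstract representation.

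\vskip1mm

\noindent {\rm (a)} If ${\rm char}~K \neq p$, then $\rho(G(k))$ is virtually nilpotent. If ${\rm char}~K = 0$, it is virtually abelian.

\vskip1mm

\noindent {\rm (b)} If ${\rm char}~K = p$ and $\rho$ is irreducible, then $\rho$ takes semisimple elements to semisimple elements, and in a suitable basis
$$
\rho \circ F = \Fr_q \circ \rho .
$$
Moreover, restriction gives a bijection from the isomorphism classes of irreducible representations of $G(k^{perf})$ over $K$ to those of $G(k)$.
\end{thm}

Part (a) settles the unequal characteristic case of the Borel--Tits problem for all tame pairs, including the anisotropic forms of $E_8$. One cannot replace ``virtually abelian'' by ``finite'' (Remark \ref{R-Sharp}). Part (b) is weaker than the full theorem of Borel and Tits. It reduces the equal characteristic problem to perfect fields, but it does not produce a ring homomorphism. We do not obtain a standard description in equal characteristic, and our method says nothing when ${\rm char}~k = 0$.

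As applications, we show in Proposition \ref{P-App} that the first-order theory of $G(k)$ determines $p$, that every finite quotient of $G(k)$ has a normal Sylow $p$-subgroup, and that stable commutator length vanishes on $G(k)$.

The necessary facts about tori and Frobenius isogenies are collected in \S\ref{S-2}. Theorem \ref{T-1} is proved in \S\ref{S-3}, and \S\ref{S-4} contains the proof of Theorem \ref{T-2} together with the applications.

\section{Preliminaries on maximal tori and Frobenius isogenies}\label{S-2}

Let $G$ be a connected reductive group over a field $k$ of characteristic $p>0$. Fix separable and algebraic closures $k_s \subset \bar{k}$, and put $\Gal = {\rm Gal}(k_s/k) = \Aut(\bar{k}/k)$. We write $\mathcal{D}G$ for the derived group, $\tilde{G}$ for its simply connected cover, and $\bar{G}$ for the adjoint group. A maximal torus $T \subset G$ determines maximal tori $\tilde{T} \subset \tilde{G}$ and $\bar{T} \subset \bar{G}$. An element $g$ of any of $G, \tilde{G}, \bar{G}$ acts on all three groups by an inner automorphism $\Int(g)$.

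Recall that $G$ has a maximal $k$-torus \cite[18.2]{Bo}. Applying this to the connected centralizer of a semisimple element $g \in G(k)$, in which $g$ is central, one sees that $g$ lies in a maximal $k$-torus of $G$.

Tameness will be used only through the next lemma. Bounds of this kind are familiar from the theory of torsion primes (cf.\ \cite[\S 2]{Se}), but we include a proof.

\begin{lemma}\label{L-Tame}
Let $(G,k)$ be a tame pair. Then $\tilde{G}(k_s) \to \bar{G}(k_s)$ is surjective, and there is a positive integer $m$ prime to $p$ that annihilates $H^1(k, \tilde{T})$ and $H^1(k, \bar{T})$ for every maximal $k$-torus $T \subset G$.
\end{lemma}
\begin{proof}
Let $\Phi$ be the absolute root system. The group $\Gal$ acts on the character groups of $\tilde{T}$ and $\bar{T}$ through $\Aut(\Phi)$. By Hilbert's Theorem 90, both cohomology groups are therefore annihilated by $\vert \Aut(\Phi) \vert$. So for the second assertion it suffices to show that they have no $p$-torsion.

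If $k$ is perfect, then $k_s = \bar{k}$ and the $p$-th power map is bijective on the $k_s$-points of any torus. Both assertions follow.

Now suppose that $p$ satisfies the conditions of the table. Then the isogeny $\tilde{G} \to \bar{G}$ has degree prime to $p$. It is thus \'etale, hence surjective on $k_s$-points. Multiplication by this degree on $\tilde{T}$ factors through $\bar{T}$, so we only need to treat $\bar{T}$, whose character group is the root lattice $\Z\Phi$.

Restriction to an extension of degree prime to $p$ is injective on $p$-torsion, so we may assume that $\Gal$ acts through a $p$-subgroup $P \subset \Aut(\Phi)$. By Shapiro's lemma, we may also assume that $\Phi$ is irreducible. The automorphism group of the Dynkin diagram then has order prime to $p$, so $P$ lies in the Weyl group $W$. For $G_2$ and $F_4$ we have $p \nmid \vert W \vert$, so $\bar{T}$ is split and we are done.

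In each remaining case, $W$ contains a symmetric group $\Sigma$ of index prime to $p$, and after conjugation we may assume that $P \subset \Sigma$. We specify $\Sigma$, together with a permutation $\Sigma$-lattice $Y$ and $\Sigma$-maps $\Z\Phi \to Y \to \Z\Phi$ whose composition is multiplication by an integer $d$ prime to $p$.

\vskip1mm

\noindent $\bullet$ For $B_n$, $C_n$, $D_n$, take $\Sigma = S_n$, whose index is a power of $2$. The root lattice has index at most $2$ in $Y = \Z^n$, so we can take $d=2$.

\vskip1mm

\noindent $\bullet$ For $A_n$, take $\Sigma = W$. The root lattice is the orthogonal complement of $\kappa = (1, \dots, 1)$ in $Y = \Z^{n+1}$. The map $y \mapsto (\kappa \cdot \kappa) y - (y \cdot \kappa)\kappa$ gives $d = n+1$.

\vskip1mm

\noindent $\bullet$ For $E_n$, the root lattice is the orthogonal complement of $\kappa = (-3, 1, \dots, 1)$ in $Y = \Z^{1+n}$ with respect to the form $y_0^2 - y_1^2 - \cdots - y_n^2$ (see \cite[Ch.~IV]{Ma}). Take $\Sigma = S_n$, permuting the last $n$ coordinates. Its index is $72$, $576$, $17280$ for $n = 6,7,8$, respectively. The same formula gives $d = 9-n$.

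\vskip1mm

\noindent Thus multiplication by $d$ on $\bar{T}$ factors through a quasi-trivial torus. Hence $d$ annihilates $H^1(k, \bar{T})$.
\end{proof}

Next, let $G_0$ be the split reductive $\F_p$-group with the same root datum as $G$, and let $T_0 \subset G_0$ be a split maximal torus. For a power $q>1$ of $p$, let $\Fr_q \colon G_0 \to G_0$ be the Frobenius endomorphism; its restriction to $T_0$ is the $q$-th power map. Choose a $k_s$-isomorphism $\iota \colon G_0 \to G$. By a {\it $q$-Frobenius} of $G$ we mean a $k_s$-endomorphism of the form
$$
\Int(g) \circ \iota \circ \Fr_q \circ \iota^{-1}, \ \ \ g \in \bar{G}(k_s).
$$
Such a map is a purely inseparable isogeny, and in particular it is bijective on $G(\bar{k})$. The composition of a $q$-Frobenius and a $q'$-Frobenius is a $qq'$-Frobenius. We say that a $q$-Frobenius is {\it adapted} to a maximal torus $T$ if it restricts to the $q$-th power map on $T$.

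\begin{lemma}\label{L-Frob}
{\rm (i)} The notion of $q$-Frobenius does not depend on $\iota$. If $F$ is a $q$-Frobenius, then so is ${}^{\sigma}F = \sigma \circ F \circ \sigma^{-1}$ for every $\sigma \in \Gal$.

\vskip1mm

\noindent {\rm (ii)} Let $T$ be a maximal $k$-torus. The set of $q$-Frobenius maps adapted to $T$ is nonempty and $\Gal$-stable, and $\bar{T}(k_s)$ acts on it simply transitively by $F \mapsto \Int(u) \circ F$.
\end{lemma}
\begin{proof}
(i) Any other $k_s$-isomorphism has the form $\iota' = \iota \circ \Int(h) \circ \theta$, where $h$ is a $k_s$-point of the adjoint group of $G_0$ and $\theta$ is an automorphism defined over $\F_p$ (see \cite[Theorem 7.1.9]{C}). Since $\theta$ commutes with $\Fr_q$, we have
$$
\iota' \circ \Fr_q \circ \iota'^{-1} = \Int\bigl(\iota(h \Fr_q(h)^{-1})\bigr) \circ \iota \circ \Fr_q \circ \iota^{-1}.
$$
This proves the first claim. The second follows by taking $\iota' = {}^{\sigma}\iota$.

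(ii) Maximal tori are conjugate over $k_s$, so we can choose $\iota$ with $\iota(T_0) = T$. Then $\iota \circ \Fr_q \circ \iota^{-1}$ is adapted to $T$. Its composition with $\Int(g)$ is adapted exactly when $g$ centralizes $T$, that is, when $g \in \bar{T}(k_s)$. Distinct elements $g$ give distinct maps. Finally, the set is $\Gal$-stable because $T$ is defined over $k$.
\end{proof}

\begin{rem}\label{R-Lift}
The formula defining a $q$-Frobenius $F$ also defines compatible $k_s$-endomorphisms of $\bar{G}$ and $\tilde{G}$, which we again denote by $F$. They are uniquely determined by their compatibility with $F$, because $G(\bar{k}) \to \bar{G}(\bar{k})$ is surjective and $\tilde{G}(\bar{k})$ is a perfect central extension of $\bar{G}(\bar{k})$. Their formation therefore commutes with composition and with the action of $\Gal$. We have $F \circ \Int(g) = \Int(F(g)) \circ F$. If $F$ is adapted to $T$, the proof of Lemma \ref{L-Frob}(ii) shows that it is the $q$-th power map on $\bar{T}$ and $\tilde{T}$ as well.
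\end{rem}

\section{Proof of Theorem \ref{T-1}}\label{S-3}

Let $(G,k)$ be a tame pair, and let $m$ be the integer provided by Lemma \ref{L-Tame}. The obstructions that we have to remove are classes in the cohomology of maximal tori. Replacing an $r$-Frobenius by its $j$-th iterate will multiply such a class by
$$
s_j(r) = 1 + r + \cdots + r^{j-1}.
$$
If $r>1$ is a power of $p$, then $r$ is a unit modulo $m(r-1)$. Hence $m$ divides $s_j(r)$ for infinitely many $j$.

\begin{lemma}\label{L-Periodic}
For some power $r$ of $p$, the group $G$ has an $r$-Frobenius that is defined over $k$.
\end{lemma}
\begin{proof}
Choose a maximal $k$-torus $T$ and a $p$-Frobenius $F_1$ adapted to it. By Lemma \ref{L-Frob}, we have ${}^{\sigma}F_1 = \Int(u_{\sigma}) \circ F_1$ for a continuous cocycle $u \colon \Gal \to \bar{T}(k_s)$. Since $F_1 \circ \Int(u_\sigma) = \Int(u_\sigma^p) \circ F_1$, it follows that
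$$
{}^{\sigma}(F_1^j) = \Int\bigl(u_{\sigma}^{s_j(p)}\bigr) \circ F_1^j .
$$
Take $j \geq 1$ with $m \mid s_j(p)$. Then there is $t \in \bar{T}(k_s)$ such that $u_{\sigma}^{s_j(p)} = t \, \sigma(t)^{-1}$ for all $\sigma$. The $p^j$-Frobenius $\Int(t) \circ F_1^j$ is fixed by $\Gal$, and so it is defined over $k$.
\end{proof}

The second lemma shows that one iterate of this map works for all the tori at once.

\begin{lemma}\label{L-Conj}
Let $F_0$ be an $r$-Frobenius defined over $k$, and let $j \geq 1$ satisfy $m \mid s_j(r)$. Then for every maximal $k$-torus $T \subset G$, there exists $c \in \tilde{G}(k)$ such that $\Int(c) \circ F_0^j$ is adapted to $T$.
\end{lemma}
\begin{proof}
By Lemmas \ref{L-Frob}(ii) and \ref{L-Tame}, there is $g \in \tilde{G}(k_s)$ such that $F_T = \Int(g) \circ F_0$ is adapted to $T$. The map ${}^{\sigma}F_T = \Int(\sigma(g)) \circ F_0$ is also adapted to $T$. Therefore $v_{\sigma} = \sigma(g) g^{-1}$ is a cocycle with values in $\tilde{T}(k_s)$.

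Define $g_1 = g$ and $g_{i+1} = g F_0(g_i)$, so that $F_T^i = \Int(g_i) \circ F_0^i$. We claim that
$$
\sigma(g_i) = v_{\sigma}^{s_i(r)} g_i .
$$
This is clear for $i=1$. If it holds for $i$, then, because $F_0$ commutes with $\sigma$ and $F_T$ is the $r$-th power map on $\tilde{T}$, we get
$$
\sigma(g_{i+1}) = v_{\sigma} \, g \, F_0\bigl(v_{\sigma}^{s_i(r)}\bigr) F_0(g_i) = v_{\sigma} \, F_T\bigl(v_{\sigma}^{s_i(r)}\bigr) \, g_{i+1} = v_{\sigma}^{1 + r s_i(r)} g_{i+1}.
$$
This proves the claim.

Since $m \mid s_j(r)$, there is $t \in \tilde{T}(k_s)$ with $v_{\sigma}^{s_j(r)} = t \, \sigma(t)^{-1}$ for all $\sigma$. The element $c = t g_j$ is then fixed by $\Gal$, and $\Int(c) \circ F_0^j = \Int(t) \circ F_T^j$ is adapted to $T$.
\end{proof}

\vskip2mm

\noindent {\it Proof of Theorem \ref{T-1}.} Let $F_0$ be an $r$-Frobenius as in Lemma \ref{L-Periodic}. Choose $j \geq 2$ with $m \mid s_j(r)$, and set $F = F_0^j$ and $q = r^j$. For each $T$, the image in $G(k)$ of the element given by Lemma \ref{L-Conj} has the required property. The last assertion follows because every semisimple element of $G(k)$ lies in a maximal $k$-torus. \hfill $\Box$

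\begin{rem}\label{R-Perf}
The isogeny $F$ is bijective on $G(\bar{k})$ and commutes with $\Gal$, so it induces an automorphism of $G(k^{perf})$. Being a $q$-Frobenius, it has a power that moves any given point of $G(\bar{k})$ into $G(k_s)$. Hence
\begin{equation}\label{E-Perf}
G(k^{perf}) = \bigcup_{i \geq 0} F^{-i}(G(k)).
\end{equation}
As $F$ preserves semisimplicity, it follows that $F(g)$ is conjugate to $g^q$ in $G(k^{perf})$ for every semisimple $g \in G(k^{perf})$.
\end{rem}

\begin{rem}
The construction needs some restriction on $p$. A $q$-Frobenius defined over $k$ identifies $G$ with its base change along $a \mapsto a^q$. If $G = SL_1(D)$ for a division algebra $D$ of degree $p$, this base change is split, whereas $G$ is anisotropic. We do not know whether Theorem \ref{T-2}(a) holds for all pairs that are not tame.
\end{rem}

\section{Proof of Theorem \ref{T-2} and applications}\label{S-4}

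From now on $(G,k)$ is a tame pair, $k$ is infinite, and $F$ and $q$ are as constructed in \S\ref{S-3}. The group $\Gamma = G(k)$ is Zariski-dense in $G$ by \cite[18.3]{Bo}, and hence so are its subgroups of finite index.

We call an endomorphism $F$ of an abstract group $\Lambda$ an {\it Adams endomorphism} of degree $q$ if $F(x)$ is conjugate to $x^q$ for {\it every} $x \in \Lambda$. Such an endomorphism maps each normal subgroup into itself, so it induces an Adams endomorphism of each quotient. Composing it with an inner automorphism gives another Adams endomorphism. Theorem \ref{T-1} controls only the semisimple elements of $\Gamma$, but the following lemma shows that this is enough.

\begin{lemma}\label{L-Dense}
{\rm (i)} Let $M$ be a linear algebraic group over an algebraically closed field, and let $\theta \colon \Gamma \to M$ be a homomorphism with Zariski-dense image. Then the images of the semisimple elements of $\Gamma$ are Zariski-dense in $M$.

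\vskip1mm

\noindent {\rm (ii)} Let $N$ be a normal subgroup of $\Gamma$ whose Zariski closure in $G$ contains $\mathcal{D}G$. Then $F(N) \subset N$, and $F$ induces an Adams endomorphism of $\Gamma/N$ of degree $q$.
\end{lemma}
\begin{proof}
Let $\Omega \subset G(\bar{k})$ be the dense open set of regular semisimple elements.

(i) The subgroup $\Delta = \theta^{-1}(M^{\circ})$ has finite index, so it is dense in $G$. The translates $\Omega \delta$ with $\delta \in \Delta$ therefore cover $G(\bar{k})$, and finitely many of them suffice. Thus each coset $\gamma\Delta$ is a union of finitely many right translates of $\gamma\Delta \cap \Omega$ by elements of $\Delta$. Since $\theta(\gamma\Delta)$ is dense in the irreducible variety $\theta(\gamma) M^{\circ}$, so is $\theta(\gamma\Delta \cap \Omega)$.

(ii) The set $\Omega$ is stable under multiplication by the center, so it meets every coset of $\mathcal{D}G$. Let $x \in \Gamma$. Since $\mathcal{D}G$ is irreducible, it meets the open set $\Omega \cap x^{-1}\Omega$, and hence so does $N$. In other words, there is $y \in N$ such that both $y$ and $xy$ are semisimple.

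Taking $x \in N$, we see that $N$ is generated by its semisimple elements. Theorem \ref{T-1} then gives $F(N) \subset N$. Taking $x$ arbitrary, we see that every element of $\Gamma/N$ has a semisimple representative, which proves the second claim.
\end{proof}

Now let $\rho \colon \Gamma \to GL_n(K)$ be a representation over an algebraically closed field. Let $M$ be the Zariski closure of
$$
\{ (\rho(g), \rho(F(g))) \mid g \in \Gamma \} \subset GL_n(K) \times GL_n(K).
$$
By Theorem \ref{T-1} and Lemma \ref{L-Dense}(i),
\begin{equation}\label{E-Adams}
b \ \text{and} \ a^q \ \text{have the same characteristic polynomial for all} \ (a,b) \in M.
\end{equation}
The proof of Theorem \ref{T-2}(a) has two steps. The first uses only (\ref{E-Adams}).

\begin{prop}\label{P-Solv}
If ${\rm char}~K \neq p$, then $\rho(\Gamma)$ is virtually solvable.
\end{prop}
\begin{proof}
Let $V_1$ and $V_2$ be the semisimplifications of the two $M^{\circ}$-modules given by the projections to $GL_n(K)$. They are modules over the reductive group $L = M^{\circ}/R_u(M^{\circ})$. Suppose that $\rho(\Gamma)$ is not virtually solvable. Then the derived group of $L$ acts nontrivially on $V_1$. Hence, for some root of $L$, the associated homomorphism $SL_2 \to L$ makes $V_1$ a nontrivial $SL_2$-module.

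Identify the weights of the diagonal torus of $SL_2$ with integers. By (\ref{E-Adams}), the weights of $V_2$ are those of $V_1$ multiplied by $q$. So $V_2$ is a nontrivial $SL_2$-module all of whose weights are divisible by $q$.

The upper unitriangular group acts nontrivially on $V_2$, by operators $u(t) = \sum_{i \geq 0} t^i E_i$, where $E_0 = 1$ and $E_i$ raises weights by $2i$. Let $i>0$ be minimal with $E_i \neq 0$. Then $q \mid 2i$. On the other hand, comparing the terms of degree $i$ in $u(s+t) = u(s)u(t)$ gives $(s+t)^i = s^i + t^i$ in $K[s,t]$. Therefore $i$ is $1$ or a power of ${\rm char}~K$, and in particular it is prime to $p$. It follows that $q \mid 2$, contradicting $q>2$.
\end{proof}

In the second step we apply the defining relation of an Adams endomorphism to unipotent elements, and then apply it again to the conjugating elements. We will use B.\,H.~Neumann's lemma \cite{N}: if a group is the union of finitely many subgroups, then one of them has finite index.

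\begin{prop}\label{P-Nilp}
Let $\Lambda \subset GL_n(K)$ be a virtually solvable group with an Adams endomorphism $F$ of degree $q>1$, where $q \neq 0$ in $K$. Then $\Lambda$ is virtually nilpotent. If ${\rm char}~K = 0$, it is virtually abelian.
\end{prop}
\begin{proof}
Let $H$ be the Zariski closure of $\Lambda$, let $U$ be the unipotent radical of $H^{\circ}$, and put $\Delta = \Lambda \cap H^{\circ}$. Then $S = H^{\circ}/U$ is a torus, on which $\Lambda$ acts through the finite group $\Lambda/\Delta$.

For $\gamma \in \Lambda$, the elements $\delta \in \Delta$ satisfying $F(\delta) \equiv \gamma \delta^q \gamma^{-1} \pmod U$ form a subgroup. There are only finitely many such subgroups and they cover $\Delta$, so one of them has finite index. After composing $F$ with an inner automorphism, we may therefore assume that
\begin{equation}\label{E-Norm}
F(\delta) \equiv \delta^q \pmod U \ \ \ \text{for all} \ \delta \in \Delta_0,
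\end{equation}
where $\Delta_0 \subset \Delta$ is a normal subgroup of finite index in $\Lambda$. The image of $\Delta_0$ in $S$ is dense.

Filter $V = K^n$ by the $H$-stable subspaces $V_i$, where $V_i = 0$ for $i \leq 0$ and $V_i/V_{i-1} = (V/V_{i-1})^U$ for $i>0$. For $j \geq 1$, set
$$
U_j = \{ u \in U \mid (u-1)V_i \subset V_{i-j} \ \text{for all} \ i \}.
$$
These subgroups are normal in $H$, and $U_1 = U$, $U_n = 1$. The map $u \mapsto u-1$ embeds $U_j/U_{j+1}$ equivariantly in the rational $H/U$-module
$$
\bigoplus_i {\rm Hom}(V_i/V_{i-1}, \, V_{i-j}/V_{i-j-1}).
$$
Fix $j$, and let $A$ be the image of $\Lambda \cap U_j$ in this module. We will show that $\Delta$ acts trivially on $A$. Since $[\Delta, \Delta] \subset \Lambda \cap U$, this will prove that $\Delta$ is nilpotent.

The map $F$ induces an additive endomorphism of $A$, which satisfies
\begin{equation}\label{E-Module}
F(\gamma v) = F(\gamma) F(v) \ \ \ \text{and} \ \ \ F(v) \in q \Lambda v \ \ \ \ (\gamma \in \Lambda, \ v \in A).
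\end{equation}
For a character $\chi$ of $S$, let $v_{\chi}$ denote the component of weight $\chi$ of a vector $v$. Let $X$ be the finite set of nontrivial $\chi$ such that $v_{\chi} \neq 0$ for some $v \in A$. It is permuted by $\Lambda$, and we must show that it is empty.

Suppose that $X$ is not empty. For $\chi \in X$, the group $\chi(\Delta)$ is infinite, so the subgroup $\{ v \in A \mid v_{\chi} = 0 \}$ has infinite index in $A$. By Neumann's lemma, there exists $v \in A$ with $v_{\chi} \neq 0$ for all $\chi \in X$. This property of $v$ is preserved by $\Lambda$ and, by (\ref{E-Module}), also by $F$. Fix such a $v$, a character $\chi \in X$, and a finite set of representatives for $\Lambda/\Delta_0$.

Let $\eta \in \Delta_0$, and apply (\ref{E-Norm}) and (\ref{E-Module}) to $(1 - \eta)v$. We obtain a representative $\gamma$ and an element $\varepsilon \in \Delta_0$ such that
$$
(1 - \eta^q) F(v) = q \, \varepsilon \, (1 - \eta') \, \gamma v, \ \ \ \text{where} \ \eta' = \gamma \eta \gamma^{-1} \in \Delta_0 .
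$$
Applying $F$ to this equality and using (\ref{E-Norm}) again gives
$$
(1 - \eta^{q^2}) F^2(v) = q \, \varepsilon^q \, (1 - \eta'^{\,q}) \, F(\gamma v).
$$
The $\chi$-components of $F(v)$, $\gamma v$, $F^2(v)$ and $F(\gamma v)$ are all nonzero. For each representative $\gamma$, fix a linear form on the $\chi$-weight space that vanishes on none of these four components. Put $\psi = \chi \circ \Int(\gamma)$. Taking $\chi$-components in the two equalities and applying this form, we get
$$
1 - \chi(\eta)^q = c_1 \, \chi(\varepsilon) (1 - \psi(\eta)), \ \ \ \ 1 - \chi(\eta)^{q^2} = c_2 \, \chi(\varepsilon)^q (1 - \psi(\eta)^q),
$$
where $c_1, c_2 \in K^{\times}$ depend only on $\gamma$. Eliminating $\chi(\varepsilon)$, we find that the equation
\begin{equation}\label{E-Char}
c_2 \, (1 - \chi^q)^q \, (1 - \psi^q) = c_1^q \, (1 - \chi^{q^2}) \, (1 - \psi)^q
\end{equation}
holds at $\eta$. There are finitely many $\gamma$, and $\Delta_0$ has dense image in the irreducible variety $S$. Hence for some $\gamma$, equation (\ref{E-Char}) holds identically on $S$.

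Since $\gamma$ acts on $S$ with finite order, either $\psi = \chi^{\pm 1}$, or $\chi$ and $\psi$ are linearly independent in the character group. In the latter case $(\chi, \psi) \colon S \to \G_m^2$ is surjective. So in both cases there is $s \in S$ such that $\chi(s)$ is a primitive $q^2$-th root of unity and $\psi(s)^q \neq 1$. At $s$, the right side of (\ref{E-Char}) vanishes and the left side does not. This contradiction shows that $\Delta$, and hence $H^{\circ}$, is nilpotent.

Finally, let ${\rm char}~K = 0$ and suppose that $H^{\circ}$ is not abelian. Replace $H$ by its quotient by $[H^{\circ}, [H^{\circ}, H^{\circ}]]$, and $\Lambda$ by its image. Then $Z = [H^{\circ}, H^{\circ}]$ is a nonzero vector group, central in $H^{\circ}$, on which $\Lambda$ acts linearly through a finite group. The argument that gave (\ref{E-Norm}) applies equally to the abelian quotient $H^{\circ}/Z$. So we may assume that $F(\delta) \equiv \delta^q \pmod Z$ for all $\delta$ in a subgroup of finite index in $\Delta$.

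This subgroup is dense in $H^{\circ}$, so it contains elements $x, y$ whose commutator $z = [x,y] \in Z$ is nonzero. In additive notation, $F(z) = [x^q, y^q] = q^2 z$. But we also have $F(z) = q \gamma z$ for some $\gamma \in \Lambda$. Thus $q$ is an eigenvalue of an operator of finite order, which is absurd.
\end{proof}

\vskip2mm

\noindent {\it Proof of Theorem \ref{T-2}.} (a) By Proposition \ref{P-Solv}, the kernel of $\rho$ contains a term of the derived series of a subgroup of finite index in $\Gamma$. That subgroup is dense in $G$ and $\mathcal{D}G$ is perfect, so the closure of $\ker \rho$ contains $\mathcal{D}G$. By Lemma \ref{L-Dense}(ii), the group $\rho(\Gamma)$ has an Adams endomorphism of degree $q$. Now apply Proposition \ref{P-Nilp}.

(b) In characteristic $p$, the matrices $a^q$ and $\Fr_q(a)$ have the same characteristic polynomial. By (\ref{E-Adams}) and the Brauer--Nesbitt theorem, $\rho \circ F$ and $\Fr_q \circ \rho$ therefore have the same composition factors. The second of these is irreducible, so $\rho \circ F = \Int(h) \circ \Fr_q \circ \rho$ for some $h \in GL_n(K)$. By Lang's theorem \cite[\S 16]{Bo}, we can write $h = z^{-1} \Fr_q(z)$ with $z \in GL_n(K)$. Replacing $\rho$ by $\Int(z) \circ \rho$, we obtain
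\begin{equation}\label{E-Equiv}
\rho \circ F = \Fr_q \circ \rho .
\end{equation}

Let $g \in \Gamma$ be semisimple, and let $u$ be the unipotent part of $\rho(g)$. By (\ref{E-Equiv}) and Theorem \ref{T-1}, the matrix $\Fr_q(\rho(g))$ is conjugate to $\rho(g)^q$, so $\Fr_q(u)$ is conjugate to $u^q$. Thus $u$ and $u^q$ have the same order. Since this order is a power of $p$, we get $u=1$.

It remains to compare $\Gamma$ with $\Gamma' = G(k^{perf})$. By (\ref{E-Perf}) and (\ref{E-Equiv}), the formula
$$
g \mapsto \Fr_q^{-i} \bigl(\rho(F^i(g))\bigr), \ \ \ i \gg 0,
$$
defines a representation of $\Gamma'$ that extends $\rho$. So every irreducible representation of $\Gamma$ is the restriction of an irreducible representation of $\Gamma'$.

Conversely, let $\rho'$ be an irreducible representation of $\Gamma'$. By Remark \ref{R-Perf}, the arguments above apply to $\Gamma'$ with the same $F$, so we may assume that $\rho'$ satisfies (\ref{E-Equiv}). Let $B$ be the $K$-span of $\rho'(\Gamma)$. Then the span of $\rho'(F^{-i}(\Gamma))$ is $\Fr_q^{-i}(B)$, which contains $B$ and has the same dimension. By (\ref{E-Perf}), $B$ is the span of $\rho'(\Gamma')$. Hence $\rho' \vert_{\Gamma}$ is irreducible.

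Finally, for $g \in \Gamma'$ and $i$ large, the eigenvalues of $\rho'(g)$ are the $q^i$-th roots of those of $\rho'(F^i(g))$, and $F^i(g) \in \Gamma$. So $\rho' \vert_{\Gamma}$ determines the characteristic polynomials of $\rho'$, and therefore its isomorphism class. \hfill $\Box$

\begin{rem}\label{R-Sharp}
The image in Theorem \ref{T-2}(a) can be infinite even when $G$ is absolutely almost simple and simply connected. Let $k_0$ be an infinite field of odd characteristic containing a nonsquare $a$. Let $D$ be the quaternion division algebra $(a,t)$ over $k = k_0((t))$, and let $G = SL_1(D)$. The $t$-adic valuation extends to $D$ with residue field $k_0(\sqrt{a})$, and reduction maps $G(k)$ onto the norm one group of $k_0(\sqrt{a})/k_0$. This infinite abelian group either has an element of infinite order or consists of roots of unity. In both cases it has a character to $\C^{\times}$ with infinite image.
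\end{rem}

We end with some consequences for the abstract structure of $G(k)$. One of them concerns the conjecture of Prasad and A.~Rapinchuk that all finite quotients of $G(k)$ are solvable (see \cite{CM}). That conjecture was proved for multiplicative groups of division algebras in \cite{RSS}. For simply connected groups over global function fields, it follows from the Margulis--Platonov conjecture, for which see the recent preprint \cite{OAI}. Part (ii) below is weaker than solvability, but it applies to every tame pair.

\begin{prop}\label{P-App}
Let $(G,k)$ be a tame pair, with $k$ infinite of characteristic $p$.

\vskip1mm

\noindent {\rm (i)} Suppose that $G$ is not a torus, and let $G'$ be a linear algebraic group over a field $k'$. If $G(k)$ embeds in $G'(k')$, or is elementarily equivalent to it, then ${\rm char}~k' = p$.

\vskip1mm

\noindent {\rm (ii)} Every finite quotient of $G(k)$ has a normal Sylow $p$-subgroup. In particular, its nonabelian composition factors have order prime to $p$.

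\vskip1mm

\noindent {\rm (iii)} Every homogeneous quasimorphism $G(k) \to \R$ is a homomorphism. Equivalently, stable commutator length vanishes on the commutator subgroup of $G(k)$.
\end{prop}
\begin{proof}
(i) The group $G(k)$ is dense in $G$, so it is not virtually solvable. The case of an embedding thus follows from Theorem \ref{T-2}(a). If the two groups are elementarily equivalent, they have isomorphic ultrapowers by the Keisler--Shelah theorem. These are the groups of points of $G$ and $G'$ over the corresponding ultrapowers of $k$ and $k'$. Ultrapowers preserve both the characteristic and tameness, so we are back in the first case.

(ii) By Lemma \ref{L-Dense}(ii), a finite quotient $\Lambda$ has an Adams endomorphism $F$ of degree $q$. Then $F^i(x)$ is conjugate to $x^{q^i}$ for all $x \in \Lambda$. For large $i$, the kernel of $F^i$ is therefore the set of all elements of $p$-power order. So this set is a normal subgroup.

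(iii) Let $\varphi$ be a homogeneous quasimorphism, with defect
$$
d = \sup_{x,y} \vert \varphi(xy) - \varphi(x) - \varphi(y) \vert < \infty .
$$
Such a function is constant on conjugacy classes, so $\varphi(F(g)) = q \varphi(g)$ for semisimple $g$. Every element of $G(k)$ has a $p$-power that is semisimple, so by homogeneity $\varphi \circ F = q \varphi$. Since $F$ is an endomorphism, $\varphi \circ F$ has defect at most $d$. Thus $qd \leq d$, and $d = 0$. The reformulation is Bavard duality \cite{Ba}.
\end{proof}

\end{document}
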